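\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
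\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}

\begin{document}

\title[Finiteness of the Hilbert eigenvariety]{On the finiteness of the Hilbert eigenvariety at wildly ramified weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any totally real field and $p$ any prime. Consider a locally algebraic weight whose character is wildly ramified, and more ramified than $F$, at every prime above $p$. We prove that over a neighborhood of this weight the Hilbert eigenvariety is a disjoint union of finite coverings of the weight space, each of constant slope. For definite quaternion algebras over $F$, we deduce that the slopes at such a weight form finitely many $[F:\bQ]$-dimensional arithmetic progressions, a periodicity conjectured by Birkbeck.
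\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $F$ a totally real field of degree $d$. Overconvergent Hilbert eigenforms over $F$ of finite slope and fixed tame level are parametrized by an eigenvariety $\cE$, which lies over a weight space $\cW$ \cite{CM,Buz,AIP}. The map $\cE\to\cW$ is finite locally on the source, but it has infinite degree. The construction gives no control on how far the slope can move in a family, and it is a basic problem to decide how close this map is to being proper.

Coleman and Mazur asked whether a family of finite slope over a punctured disc can acquire infinite slope at the puncture. For $F=\bQ$ it cannot. This was shown in special cases by Buzzard-Calegari \cite{BuCa} and Calegari \cite{Cal}, and in general by Diao-Liu \cite{DL}; another proof is due to Ye \cite{Ye}. Hattori \cite{Hat} obtained this kind of properness for the Hilbert eigenvariety at integral weights, for odd unramified $p$ with residue degrees at most two. Recently Zhu \cite{Zhu} proved it for all $F$ and $p$ under a condition on Sen weights, and unconditionally if only one prime lies above $p$.

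Much more is expected when the nebentypus is wildly ramified. There the components of $\cE$ should be proper in the usual sense, that is, finite over the weight space, and the slopes should be periodic. For $F=\bQ$, results of this type were obtained by Buzzard-Kilford \cite{BuKi}, Wan-Xiao-Zhang \cite{WXZ} and Liu-Wan-Xiao \cite{LWX}; see \cite{An} for a local counterpart. Johansson-Newton \cite{JN} and Ren-Zhao \cite{RZ} extended them to primes which split completely in $F$. The method of \cite{LWX,JN,RZ} depends on the fact that an upper and a lower bound for a Newton polygon touch, which is a feature of $\mathit{GL}_2(\bQ_p)$. For real quadratic fields, Birkbeck \cite{Bir} computed slopes also at inert primes, and he conjectured that in general they form $d$-dimensional progressions.

In this paper we prove the finiteness and the periodicity at wild weights, with no assumption on $F$, on $p$ or on the residual Galois representations.

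We need some notation. Let $K/\bQ_p$ be a finite extension. We call a finite order character of $\cO_K^\times$ \emph{wild} if, viewed as a character of inertia, it is non-trivial on some upper ramification subgroup $G_{\bQ_p}^j$ with $j>0$ and $G_{\bQ_p}^j\subseteq G_K$. If $K/\bQ_p$ is at most tamely ramified, this just says that its conductor exponent is at least two. For any $K$, all but finitely many finite order characters are wild.

Put $\cO_p=\cO_F\otimes\bZ_p$ and let $\Sigma$ be the set of embeddings $F\to\Qpbar$. Let $\cW$ be the space of pairs $\lambda=(\nu,w)$ of characters of $\cO_p^\times$ and $\bZ_p^\times$. We fix a finite order character $\psi$ of $\cO_p^\times$ and put
\[
\kappa_\lambda=\psi\cdot\nu^2\cdot(w\circ\Nm).
\]
Let $\cE\to\cW$ be Buzzard's eigenvariety for a totally definite quaternion algebra over $F$ which is split above $p$, of any tame level (\S\ref{SecDef}). A point of $\cE$ has $U_\frp$-eigenvalues $a_\frp$ for $\frp\mid p$. Its \emph{slope} is the tuple $(v_\frp(a_\frp))_\frp$, where $v_\frp$ takes the value one on a uniformizer of $F_\frp$. Let $m_\lambda(\alpha)$ be the dimension of the space of overconvergent forms of weight $\lambda$ and slope $\alpha$, and put
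\[
H_\lambda=\sum_\alpha m_\lambda(\alpha)\prod_{\frp\mid p}X_\frp^{\alpha_\frp}.
\]
Finally, we fix a point of $\cW$ of finite order and let $\Lambda$ be the set of its products with algebraic characters. For $\lambda\in\Lambda$ we have $\kappa_\lambda=\chi\prod_{\sigma\in\Sigma}\sigma^{k_\sigma}$ with integers $k_\sigma$ and a fixed finite order character $\chi=\prod_\frp\chi_\frp$. If all $k_\sigma\geq0$, this is the classical weight $(k_\sigma+2)_\sigma$ with nebentypus $\chi$.

\begin{thm}[Theorem \ref{main}]\label{intromain}
Suppose that $\chi_\frp$ is wild for every $\frp\mid p$.
\begin{enumerate}
\item There is an affinoid open subgroup $\cU\subseteq\cW$ such that, for any $\lambda\in\Lambda$, every connected component of $\cE|_{\lambda\cU}$ is finite over $\lambda\cU$ and has constant slope.
\item There is an integer $N>0$ such that, for any $\lambda\in\Lambda$,
\[
H_\lambda=\frac{P_\lambda}{\prod_{\frp\mid p}(1-X_\frp^N)^{[F_\frp:\bQ_p]}},
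\]
where $P_\lambda$ is a finite sum of monomials with positive coefficients. It is given explicitly by the classical slopes in $2^d$ weights.
\item All points of $\cE$ above $\Lambda$ are defined over one finite extension of $\bQ_p$.
\end{enumerate}
\end{thm}

The assertion (1) also holds for the eigenvariety of Andreatta-Iovita-Pilloni over any $F$ (Corollary \ref{CorAIP}). It contains the punctured disc criterion at these weights. It also gives the local constancy of slope multiplicities predicted by Gouv\^ea and Mazur, with a modulus which does not depend on the slope. Some hypothesis on $\chi$ is necessary: for $F=\bQ$ and $\chi=1$, the forms which are new at $p$ contradict (1). The assertion (2) is the periodicity in \cite[Conjecture 1]{Bir} for a fixed wild character, and (3) answers the analogue of Buzzard's question \cite[Question 4.4]{Buz2} for these forms. Our $\cU$ and $N$ are not effective, and they may depend on $\chi$ and on the level. In particular, we prove neither the value of the period nor the uniformity in $\chi$ which Birkbeck also predicts.

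The proof uses no estimate of the matrix of $U_p$. The Galois representations on $\cE$ over a bounded set of weights lie in a single affinoid family, whatever their slopes are (Lemma \ref{equicont}); this is a form of an observation of Pan \cite{Pan}. Hence their $(\varphi,\Gamma)$-modules are defined on a fixed annulus. We remove from it certain discs around the zeros of $t$, which are determined by the ramification filtration. On the remaining domain, wildness forces the triangulation to split, with a projector bounded independently of the slope (Proposition \ref{frame}). The crystalline period then has an integral winding number around each disc. The key point is that these integers are values of analytic functions on finitely many affinoids, and that they control the deformations of the triangulation (Proposition \ref{chart}). This part is modeled on the decomposition theorem of Dwork-Robba and the exponents of Christol-Mebkhout for $p$-adic differential equations (see \cite{Ked}), although we do not use those results.

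Combined with the vanishing of adjoint Selmer groups due to Newton-Thorne \cite{NT}, this places infinitely many pieces of $\cE$ in the fibers of finitely many morphisms of affinoids. So the local degrees of $\cE\to\cW$ are bounded (Proposition \ref{degree}). A Schwarz lemma then shows that the Galois representation moves very little over a small disc of weights, uniformly in the slope, and this forces the slope to be constant. The periodicity follows by means of theta operators, as was done for $F=\bQ$ in \cite{BP,LWX}.

The paper is organized as follows. Section \ref{SecCurves} collects lemmata on curves. Section \ref{SecLocal} contains the local theory. In Section \ref{SecEV} we recall the eigenvariety and its Galois representations. In Section \ref{SecDegree} we bound the local degrees, and in Section \ref{SecMain} we prove the main theorem.

Throughout, $L/\bQ_p$ is a finite coefficient field, which we enlarge finitely many times, and $|p|=p^{-1}$. Points are $\Qpbar$-valued unless they are called Berkovich points. When we work at a point, we tacitly extend scalars to a finite extension over which it is defined. The norm of a vector or a matrix is the maximum of the norms of its entries.

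\section{Lemmata on rigid analytic curves}\label{SecCurves}

\subsection{Unipotent automorphisms of a circle}

By a circle we mean an affinoid $C=\{|z|=r\}$ with $r\in|L^\times|$. Its supremum norm $|\cdot|_C$ is multiplicative. We call an automorphism $\gamma$ of $C$ \emph{unipotent} if $|\gamma(z)/z-1|_C<1$. Then $\gamma-1$ has operator norm less than one, the powers $\gamma^{p^m}$ tend to $1$, and $\gamma$ preserves residues of differential forms.

\begin{lem}\label{gap}
Let $\gamma$ be a unipotent automorphism of $C$ of infinite order and $\zeta\neq1$ a $p$-power root of unity. Then there is $c>0$ such that
\[
|\gamma\phi-\zeta\phi|_C\geq c|\phi|_C
\]
for every $\phi$ in the fraction field of $\cO(C)$. The same $c$ works after any finite extension of $L$.
\end{lem}
\begin{proof}
Write $\gamma(z)=z(1+\beta)$. Choose $m$ such that $\zeta^{p^m}=1$ and $\gamma^{p^m}(z)=z(1+\beta')$ with $0<|\beta'|_C\leq|p|^2$. For $\phi=\sum\phi_iz^i\in\cO(C)$, put $\delta(\phi)=\max_i|i\phi_i|r^i$. We have $(1+\beta')^i-1=i\beta'(1+\beta_i)$ with $|\beta_i|_C\leq|p|$. Since $\gamma-\zeta$ divides $\gamma^{p^m}-1$, this gives
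\[
|\beta'|_C\,\delta(\phi)=|\gamma^{p^m}\phi-\phi|_C\leq|\gamma\phi-\zeta\phi|_C.
\]
On the other hand, $(1+\beta)^i\to1$ as $i\to0$ in $\bZ_p$. So there is $c'$ with $|(1+\beta)^i-1|_C\leq\max\{|p(\zeta-1)|,c'|i|\}$ for all $i$, and
\[
|\gamma\phi-\phi|_C\leq\max\{|p(\zeta-1)||\phi|_C,\ c'\delta(\phi)\}.
\]
As $(\zeta-1)\phi=(\gamma\phi-\phi)-(\gamma\phi-\zeta\phi)$, these two inequalities prove the lemma for $\phi\in\cO(C)$.

A fraction can be written as $\phi_1/\phi_2$ where $\phi_2$ is a $p^n$-th power with $n$ large. Then $|\gamma(\phi_2)/\phi_2-1|_C<c$, and the inequality for $\phi_1$ implies that for $\phi_1/\phi_2$.
\end{proof}

\subsection{Perforated annuli}\label{SecPerf}

Let $\cX$ be a finite disjoint union of annuli $\{r'\leq|u|\leq r''\}$. Let $\cZ$ be the complement in $\cX$ of finitely many \emph{holes} $B=\{|u-c_B|<\rho\}$. We assume that $r'<|c_B|<r''$, that $\rho<|c_B|$, that the closed discs $\bar B=\{|u-c_B|\leq\rho\}$ are disjoint, and that all these data are rational over $L$. Let $\partial\cZ$ be the set consisting of the circles $\partial B=\bar B\setminus B$ and the boundary circles of $\cX$.

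We recall some consequences of the Mittag-Leffler decomposition \cite[Chapter 2]{FvP}. The supremum norm on $\cZ$ is $\max_{C\in\partial\cZ}|\cdot|_C$. The kernel of the residue map $\Res:\Omega^1(\cZ)\to L^{\partial\cZ}$ is the closure of the space of exact forms. By a \emph{monomial} we mean a function which on each component of $\cZ$ has the form $p^{n_0}u^{n_1}\prod_B(u-c_B)^{n_B}$ with integral exponents. Monomials form a group $\cM$ of rank $\sharp\partial\cZ$. Every unit on $\cZ$ is the product of a locally constant function, a monomial and a function $1+\phi$ with $|\phi|<1$.

The map $f\mapsto(\log|f|_C)_C$ is injective on $\cM$ by the maximum principle, and its values lie in $(\bQ\log p)^{\partial\cZ}$. Hence its image is a lattice in $\bR^{\partial\cZ}$. In particular:
\begin{equation}\label{discrete}
\begin{minipage}{0.84\textwidth}
if $\alpha$ is a unit on $\cZ$ and all $\log|\alpha|_C$ are small enough, in terms of $\cZ$ only, then $|\alpha|$ is constant on each component of $\cZ$.
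\end{minipage}
\end{equation}

Let $\frd=\sum n_y[y]$ be a divisor of degree zero on each component, supported on $L$-points outside the circles of $\partial\cZ$. For a unit $f$, put $f(\frd)=\prod f(y)^{n_y}$. Termwise integration defines a continuous linear form $I_\frd$ on $\Omega^1(\cZ)$ such that $I_\frd(d\phi)=\sum n_y\phi(y)$ and $I_\frd(df/f)=0$ for $f\in\cM$. If $f'=f\cdot(1+\phi)$ with $f\in\cM$ and $|\phi|\leq|p|^2$, then
\begin{equation}\label{expint}
|I_\frd(df'/f')|\leq|p|^2,\qquad f'(\frd)=f(\frd)\exp(I_\frd(df'/f')).
\end{equation}
The equality also holds for any deformation of such $f'$ over the dual numbers.

\subsection{A Schwarz lemma}

Let $Y$ be a smooth curve over $\Cp$. For a Berkovich point $\xi$ and a function $\phi$ near $\xi$, put
\[
\osc_\xi(\phi)=\inf_{c\in\Cp}|(\phi-c)(\xi)|.
\]
A unit on an open annulus with coordinate $z$ has the form $cz^m(1+\phi)$ with $|\phi|<1$ everywhere. We call the absolute value of the integer $m$ its \emph{degree}. Let $\bD=\{|q|<1\}$ be the open unit disc.

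\begin{lem}\label{schwarz}
Let $(q,a):Y\to\bD\times\Gm$ be a finite morphism such that $q$ is constant on no component. Suppose that $q$ and $a$ have degree at most $n\geq1$ on every open annulus in $Y$ on which $q$ has no zero. Then, for any $\phi\in\cO(Y)$ with $|\phi|\leq1$ and any Berkovich point $\xi$ of type two, we have $\osc_\xi(\phi)^n\leq|q(\xi)|$.
\end{lem}
\begin{proof}
Put $r=\osc_\xi(\phi)$ and suppose $|q(\xi)|<r^n$. The image $\phi(\xi)$ is the Gauss point of a disc with some center $c$ and radius $r$. Let $\Xi$ be the set of Berkovich points $\xi'$ such that, for some $\tau\geq1$, the image $\phi(\xi')$ is the Gauss point with center $c$ and radius $r\tau$, and
\[
|q(\xi')|\leq\tau^n|q(\xi)|,\qquad \tau^{-n}|a(\xi)|\leq|a(\xi')|\leq\tau^n|a(\xi)|.
\]
This set is closed and contains $\xi$. Since $\tau\leq r^{-1}$, it lies over a compact subset of $\bD\times\Gm$, and so it is compact. Take $\xi'\in\Xi$ with $\tau$ maximal.

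The curve $Y$ has no boundary, and $\phi$ is not constant near $\xi'$. Hence $\phi$ is finite and open near $\xi'$, and some branch at $\xi'$ maps to the direction of increasing radius. This branch is represented by an open annulus on which $q$ has no zero and $\phi-c$ is a unit of degree at least one. Along its skeleton $\tau$ increases, and $\log|q|$ and $\log|a|$ vary at most $n$ times as fast as $\log\tau$. So the skeleton lies in $\Xi$, which contradicts the maximality.
\end{proof}

We will also use the following theorem of Bartenwerfer, which extends a result of Lipshitz \cite{Lip} on isolated points.

\begin{thm}[\cite{Bar}]\label{bart}
For any morphism of $\Cp$-affinoid varieties, the number of irreducible components of the fibers over $\Cp$-points is bounded.
\end{thm}

\section{Theory of exponents for wild triangulations}\label{SecLocal}

Let $K/\bQ_p$ be a finite extension with uniformizer $\pi$. We follow the conventions of \cite{KPX}: uniformizers correspond to geometric Frobenius elements. We extend characters of $\cO_K^\times$ by $\pi\mapsto1$ and regard them also as characters of $G_K$. Fix a wild character $\chi$, and $j>0$ such that $G_{\bQ_p}^j\subseteq G_K$ and $\chi(G_{\bQ_p}^j)\neq1$.

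Let $S$ be a reduced $L$-affinoid and $V$ a continuous representation of $G_K$ on $\cO(S)^2$ whose Sen operator has determinant zero. The constants in this section depend only on these data.

\subsection{Discs defined by the ramification filtration}\label{SecDiscs}

Choose a finite Galois extension $K'/\bQ_p$ containing $K$ such that $\chi$ is trivial on $G_{K'}$ and $V|_{G_{K'}}$ is congruent to the identity modulo $12p$. Put $K'_n=K'(\mu_{p^n})$ and $\Gamma'=\Gal(K'_\infty/K)$. Let $\cR$ be the cyclotomic Robba ring of $K'$ with coefficients in $L$. By Galois descent, we identify $(\varphi,\Gamma_K)$-modules with $(\varphi,\Gamma')$-modules over $\cR$. The module $D$ attached to $V$ is free over $\cR\hat\otimes\cO(S)$, and it commutes with base change in $S$ (\cite[\S4.2]{BeCo}, \cite[Theorem 2.2.17]{KPX}).

We recall the geometry of $\cR$ from \cite{CC,Ber}. For $L$ large, it is the ring of germs of functions on a finite disjoint union of annuli $\{r<|u|<1\}$, indexed by the embeddings of the maximal unramified subfield of $K'_\infty$. The group $\Gamma'$ preserves $|u|$, and its inertia subgroup preserves each annulus. The Frobenius permutes the annuli and raises $|u|$ to the $p$-th power. The element $t$ satisfies $g(t)=\cyc(g)t$, and $dt$ has no zero. The zeros of $t$ lie on circles $|u|=r_n$ with $r_{n+1}^p=r_n$. Those of radius $r_n$ are indexed, Galois equivariantly, by the embeddings of $K'_n$, and the values of $u$ at them are the images of a uniformizer $\pi_n$ of $K'_n$. We fix a large $n$.

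Let $\cG$ be the image of $G^j_{\bQ_p}$ in $\Gamma'$. It is an open pro-$p$ subgroup. Its image in $\Gal(K'_n/\bQ_p)$ is a lower ramification group of some index $i\geq1$, namely the set of $g$ in inertia with $|g\pi_n-\pi_n|\leq r_n^{i+1}$. So two zeros of $t$ of radius $r_n$ in the same annulus have distance at most $r_n^{i+1}$ if they are in the same $\cG$-orbit, and at least $r_n^i$ otherwise. Choose radii
\[
r_n^{i+1}<\rho^+<\rho<r_n^i,\qquad r_{n-1}<r'^+<r'<r_*^p<r_n<r_*<r''<r''^+<r_{n+1}.
\]
Put $\cX=\{r'\leq|u|\leq r''\}$, and remove from it one open disc of radius $\rho$ around each $\cG$-orbit of zeros of $t$. This gives $\cZ$ as in \S\ref{SecPerf}. The radii $r'^+,r''^+,\rho^+$ give slightly larger spaces $\cX^+$ and $\cZ^+$. In each component choose a point $y$ with $|u(y)|=r_*$. Let $\mathcal{Y}$ be the set of these points, and put
\[
\frd=\sum_{y\in\mathcal{Y}}([\varphi(y)]-[y]).
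\]

An automorphism of an open annulus preserving the absolute value of the coordinate $z$ has the form $z\mapsto bz(1+\phi)$ with $|b|=1$ and $|\phi|<1$. It is an isometry on each circle. For a pro-$p$ group of such automorphisms, the reduction of $b$ is one. Applying this first to $u$ and then to $u-c_B$, we see that $\cG$ preserves every hole and acts unipotently on every circle in $\partial\cZ\cup\partial\cZ^+$.

Let $\Delta\subseteq\cG$ be the finite kernel of $\log\cyc$. Since $\chi(\cG)\neq1$, we can choose $\gamma\in\cG$ which generates $\cG/\Delta\simeq\bZ_p$ and satisfies $\zeta:=\chi(\gamma)\neq1$. It has infinite order on each circle, as is seen on $t$. We have the usual operator
\[
\nabla=\lim_{m\to\infty}\frac{\gamma^{p^m}-1}{p^m\log\cyc(\gamma)}.
\]
It commutes with $\cG$, and $d\phi=\nabla(\phi)\,dt/t$ for any function $\phi$. Let $c_0\leq1$ be a power of $|p|$ for which Lemma \ref{gap} holds for $\zeta^{\pm1}$ and all circles in $\partial\cZ\cup\partial\cZ^+$. Put $\eta=|p|c_0$.

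\begin{lem}\label{acyclic}
For any unit $f$ on $\cZ$, the operator $\phi\mapsto f^{-1}(\gamma-\zeta^{\pm1})(f\phi)$ on $\cO(\cZ)$ has an inverse of norm at most $c_0^{-1}$. The same holds for $\cZ^+$.
\end{lem}
\begin{proof}
The operator is bounded below by $c_0$, since this is so for each multiplicative norm $|\cdot|_C$. It remains to show that the closed image of $\gamma-\zeta^{\pm1}$ is everything. Let $\ell$ be a continuous linear form killing it. Then $\ell$ is invariant under a power of $\gamma$, so it kills the image of $\nabla$. The invariant form $dt/t$ is a basis of $\Omega^1(\cZ)$, and through it $\ell$ becomes a linear form on $\Omega^1(\cZ)$ which kills exact forms. Thus $\ell$ factors through $\Res$ and is $\gamma$-invariant. Since $\zeta\neq1$, we get $\ell=0$, and we conclude by the Hahn-Banach theorem.
\end{proof}

\subsection{Wild points}\label{SecWild}

There is a neighborhood $\cU_K$ of the trivial character of $\cO_K^\times$ such that, for $\delta'\in\cU_K$, the module $\cR(\delta')$ has a $\Delta$-invariant basis over $\cX^+$ on which $\gamma$ acts by a function $\theta$ with $|\theta-1|\leq\eta$. Indeed, we may lift the basis $1$ of $\cR$ to the universal family over a polydisc, average it over $\Delta$ and shrink the polydisc.

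\begin{dfn}
A point $x\in S$ is \emph{wild} if there is an exact sequence
\[
0\to\cR(\delta_1)\to D_x\to Q=\cR(\delta_2)\to0
\]
such that $\delta_1$ is unramified, no Sen weight of $\delta_2$ is zero, and $\delta_2|_{\cO_K^\times}$ is the product of $\chi$, an algebraic character and an element $\delta'\in\cU_K$.
\end{dfn}

Put $a(x)=\delta_1(\pi)$. By a \emph{period} of $x$ we mean a non-zero scalar multiple $v\in D_x$ of the standard basis of $\cR(\delta_1)$. It is fixed by $\Gamma'$, and $\varphi(v)=\underline{a}v$ for a locally constant function $\underline a$ with $\prod_{y\in\mathcal{Y}}\underline a(y)=a(x)^{m_0}$. Here $m_0$ is the residue degree of $K'_\infty/K$.

The module of an algebraic character is a $\Gamma'$-stable fractional ideal supported on the zeros of $t$ \cite[\S6.2]{KPX}. Hence $Q$ has a basis over $\cZ^+$ on which $\gamma$ acts by $\zeta\theta$. Since $\cG$ is transitive on the zeros in a hole $B$, we also have an isomorphism of $\cG$-modules
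\begin{equation}\label{QB}
Q(\bar B)\simeq t^k\cO(\bar B)\otimes\chi\otimes\cR(\delta')
\end{equation}
for some integer $k$.

\begin{lem}\label{rankone}
Let $x$ be a wild point.
\begin{enumerate}
\item $\gamma-1$ is bijective on $Q(\cZ)$, and injective on $Q(C)$ for $C\in\partial\cZ$. In particular, $V_x$ determines the triangulation and $a(x)$.
\item For any hole $B$, the cokernel of $\gamma-1$ on $Q(\bar B)^\Delta$ has dimension at most one.
\end{enumerate}
\end{lem}
\begin{proof}
Since $|\theta-1|<c_0$, the first assertion follows from Lemmata \ref{gap} and \ref{acyclic}.

For the second, we use (\ref{QB}) and the norm $|\cdot|_{\partial B}$. Suppose first that $\theta=1$. The operator is bounded below by $c_0$, so its image is closed. The dual of the cokernel consists of the continuous linear forms on $t^k\cO(\bar B)$ on which $\cG$ acts by a fixed finite order character. They kill the image of $\nabla$. Multiplying by $dt/t$, we regard them as linear forms on $t^{k-1}\Omega^1(\bar B)$ which kill $d(t^k\cO(\bar B))$. The rational forms in $u$ whose poles are among $\infty$ and the zeros of $t$ in $B$ are dense in this space. For $k\leq0$, such a form lies in $d(t^k\cO(\bar B))$ if its residues at these zeros vanish. For $k\geq1$, it does if its integrals between these zeros vanish. In both cases our linear forms lie in a subquotient of the permutation representation of $\cG$ on the zeros in $B$. The action is transitive, so each character occurs at most once.

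A general $\theta$ changes the operator by one of norm at most $\eta<c_0$. By successive approximation, an orthogonal complement of the old image and the new image still span the whole space.
\end{proof}

\subsection{Bounded splitting}

Fix a basis of $D$, and write the actions on column vectors as $m\mapsto A\gamma(m)$ and $m\mapsto\Phi\varphi(m)$. Let $C_0\geq1$ be a bound for $A$ on $S\times\cX^+$ and for $\Phi^{\pm1}$ on $S\times\mathcal{Y}$. We define the \emph{profile} of a period $v$ by
\[
h(v)=(\log|v|_C)_{C\in\partial\cZ^+},
\]
and we measure profiles by the maximum norm. Choose $C_1$ such that every vector of $\bR^{\partial\cZ^+}$ is within $C_1-1$ of the lattice of monomials. A monomial $f$ is \emph{adapted} to a section $v$ if $\log|f|_C$ and $\log|v|_C$ differ by at most $C_1$ for all $C\in\partial\cZ^+$. Thus any set of periods whose profiles are within distance one of each other has a common adapted monomial.

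\begin{prop}\label{frame}
There is $C_2\geq1$ with the following property. Let $x$ be a wild point, $v$ a period and $f$ a monomial adapted to $v$. Then there are a monomial $f'$ and a matrix $M\in\mathit{GL}_2(\cO(\cZ^+))$ with first column $v/f$ such that $|M^{\pm1}|\leq C_2$ and
\[
M^{-1}A(x)\gamma(M)=\diag\big(f/\gamma(f),\ \zeta\theta f'/\gamma(f')\big).
\]
\end{prop}
\begin{proof}
By Lemma \ref{acyclic}, $\gamma-\zeta\theta$ is bijective on $\cO(\cZ^+)$. So the basis of $Q$ lifts to a section $v'$ over $\cZ^+$ with $A\gamma(v')=\zeta\theta v'$.

Take $C\in\partial\cZ^+$. Let $v_i$ be the coordinate of $v$ of largest norm on $C$, and write $v'=\phi v+v''$ with $\phi=v'_i/v_i$. Then $|v''|_C|v|_C=|\det(v,v')|_C$. Applying $A\gamma$ gives
\[
(\gamma\phi-\zeta\theta\phi)v=\zeta\theta v''-A\gamma(v'').
\]
Lemma \ref{gap} yields $c_0|\phi v|_C\leq C_0|v''|_C$, and hence
\[
|v|_C|v'|_C\leq c_0^{-1}C_0|\det(v,v')|_C.
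\]
Take $f'$ adapted to $v'$ and put $M=(v/f,v'/f')$. Then $M$ and $\det(M)^{-1}$ are bounded on every $C\in\partial\cZ^+$ by a constant independent of $x$. The maximum principle gives the same bound on $\cZ^+$.
\end{proof}

\begin{cor}\label{locconst}
There is $\eta_0>0$ with the following property. Let $x_1,x_2$ be wild points with periods $v_1,v_2$. Suppose that $A(x_1)-A(x_2)$ on $\cX^+$, $\Phi(x_1)-\Phi(x_2)$ on $\mathcal{Y}$ and $h(v_1)-h(v_2)$ all have norm at most $\eta_0$. Then $|a(x_1)|=|a(x_2)|$.
\end{cor}
\begin{proof}
Take a common adapted monomial $f$, and let $M_i=(e_i,e'_i)$ be the matrices of Proposition \ref{frame}. Write $e_2=\alpha e_1+\beta e'_1$, so that $|\alpha|,|\beta|\leq C_2^2$. We have $A(x_1)\gamma(e_2)=(f/\gamma(f))e_2+O(\eta_0)$. The coefficient of $e'_1$ in this equation and Lemma \ref{acyclic} give $\beta=O(\eta_0)$. Applying the first row of $M_2^{-1}$ to $e_2$, we see that, for small $\eta_0$, the function $\alpha$ is a unit with bounded inverse. Therefore
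\[
|v_2-\alpha v_1|=O(\eta_0)|\alpha v_1|
\]
at every point of $\cZ^+$. In particular $|\alpha|_C=|v_2|_C/|v_1|_C$, and $|\alpha|$ is constant on each component by (\ref{discrete}).

For $y\in\mathcal{Y}$, we have $\Phi(x_i)(y)\,v_i(\varphi(y))=\underline a_i(y)v_i(y)$. Comparing norms for $i=1,2$, we obtain $|\underline a_2(y)\alpha(y)|=|\underline a_1(y)\alpha(\varphi(y))|$. Since $\varphi$ permutes the components, $\alpha$ cancels in the product over $\mathcal{Y}$.
\end{proof}

\subsection{Exponents as analytic functions}

The integers $\Res(df/f)$ for an adapted monomial $f$ can be arbitrarily large. The next proposition shows that they are nevertheless values of finitely many analytic functions. We write $\Qpbar[\varepsilon]$ for the dual numbers.

\begin{prop}\label{chart}
There are a closed polydisc $\bB$ and finitely many triples $(\cP,s,b)$, where $\cP$ is a closed subspace of an affinoid subdomain of $S\times\bB$ and $s:\cP\to\bA^{\partial\cZ}$, $b:\cP\to\bA^1$ are morphisms, with the following property. For any wild point $x$, period $v$ and monomial $f$ adapted to $v$, one of the $\cP$ has a point $z$ above $x$ such that:
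\begin{enumerate}
\item $s(z)=\Res(df/f)$ and $f(\frd)b(z)=a(x)^{m_0}$.
\item If $O\subseteq S$ is a smooth locally closed subvariety through $x$ over which $V$ is isomorphic to a constant family, then a neighborhood of $z$ in $O\times\bB$ lies in $\cP$, and $s,b$ are constant on it.
\item If $\tilde z\in\cP(\Qpbar[\varepsilon])$ lifts $z$ and $s(\tilde z)=s(z)$, then the triangulation of $D_x$ lifts to $D_{\tilde z}$. Its first parameter $\tilde\delta_1$ is unramified, and $f(\frd)b(\tilde z)=\tilde\delta_1(\pi)^{m_0}$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Construction.} Choose $m$ such that $|\gamma(f)/f-1|\leq\eta$ for all $f\in\cM^{p^m}$. Let $(f_1,f_2)$ run over representatives of the finite group $(\cM/\cM^{p^m})^2$, and put $c_1=f_1/\gamma(f_1)$ and $c_2=\zeta f_2/\gamma(f_2)$. By truncating Mittag-Leffler expansions, we find a closed polydisc $E$ in a finite-dimensional subspace of $M_2(\cO(\cZ))$ such that every matrix over $\cZ^+$ of norm at most $C_2$ is, on $\cZ$, within $|p|^2\eta/(C_0C_2)$ of a point of $E$. Put $\bB=E\times E$. Let $\cP'$ be the subdomain of $(x,M_0,M'_0)\in S\times\bB$ defined by
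\[
|M'_0M_0-1|\leq\eta,\qquad |M'_0A(x)\gamma(M_0)-\diag(c_1,c_2)|\leq\eta\quad\text{on }\cZ.
\]
In an orthonormal basis of $\cO(\cZ)$ these amount to finitely many inequalities, so $\cP'$ is a reduced affinoid. Over $\cP'\times\cZ$ the matrix $M_0$ is invertible, and $A'=M_0^{-1}A\gamma(M_0)$ is within $\eta$ of $\diag(c_1,c_2)$.

The line spanned by ${}^t(1,\phi)$ is stable under $A'\gamma$ if and only if
\[
c_2\gamma(\phi)-c_1\phi=-A'_{21}-(A'_{22}-c_2)\gamma(\phi)+(A'_{11}-c_1)\phi+A'_{12}\phi\gamma(\phi).
\]
By Lemma \ref{acyclic} for the unit $f_1/f_2$, the operator on the left has an inverse of norm at most $c_0^{-1}$. On the closed unit ball of $\cO(\cP'\times\cZ)$, the right-hand side is bounded by $\eta$ and is $\eta$-Lipschitz. Hence there is a unique solution $\phi$ in this ball, and $|\phi|\leq|p|$. The uniqueness also holds at each point of $\cP'$. In the same way we find a stable line spanned by ${}^t(\phi',1)$.

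Let $e$ and $e'$ be the images of these two vectors by $M_0$. They form a basis of $D$ over $\cP'\times\cZ$. Let $e^*$ be the first vector of the dual basis. The projector $P=e\otimes e^*$ commutes with $\gamma$, and hence with $\nabla$. Put
\[
\omega=-\langle e^*,\nabla e\rangle\,dt/t,\qquad s=\Res(\omega).
\]
On the subdomain $\cP''\subseteq\cP'$ where $|I_\frd(\omega)|\leq|p|^2$, put
\[
b=\exp(I_\frd(\omega))\prod_{y\in\mathcal{Y}}\langle e^*(y),\Phi(y)e(\varphi(y))\rangle.
\]
For each set $J$ of holes, let $\cP\subseteq\cP''$ be the closed subspace where the Laurent expansion of $P$ on $\partial B$ has no negative terms for all $B\in J$. Over $\cP$, the projector $P$ extends to these discs $\bar B$. These are our triples.

\emph{Proof of \textup{(1)} and \textup{(2)}.} Take $f'$ and $M$ as in Proposition \ref{frame}, and let $(f_1,f_2)$ represent $(f,f')$. Approximating $(M,M^{-1})$ by $(M_0,M'_0)\in\bB$, we get a point $z\in\cP'$ such that $W=M_0^{-1}M$ satisfies $|W-1|\leq|p|^2$. The uniqueness above shows that $e$ and $e'$ are proportional to the columns of $M$. More precisely, $v=f''e$ with $f''=fW_{11}$.

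Since $\nabla v=0$, we have $\omega=df''/f''$. Thus $s(z)=\Res(df/f)$, and $z\in\cP''$ by (\ref{expint}). The equation $\varphi(v)=\underline av$ gives
\[
\underline a(y)=\frac{f''(\varphi(y))}{f''(y)}\langle e^*(y),\Phi(y)e(\varphi(y))\rangle.
\]
The product over $\mathcal{Y}$ and (\ref{expint}) prove (1). We take $J$ to be the set of \emph{all} holes over which $P(z)$ extends, so that $z\in\cP$.

In the situation of (2), we transport $v$ and the columns of $M$ along $O$. Their coordinates vary continuously, so $|W-1|\leq|p|^2$ remains true near $z$ in $O\times\bB$. The same computation then proves (2).

\emph{Proof of \textup{(3)}.} Let $\tilde D$, $\tilde P$ and $\tilde e$ be the specializations at $\tilde z$. Lift $v$ to a $\Delta$-invariant section $\hat v\in\tilde D(\cX)$, and write
\[
\gamma\hat v-\hat v=\varepsilon\mu,\qquad\nabla\hat v=\varepsilon\mu'
\]
with $\mu,\mu'\in D_x(\cX)^\Delta$. We claim that the image $\bar\mu$ of $\mu$ in $Q$ lies in $(\gamma-1)Q(\bar B)$ for every hole $B$. For $B\in J$ this is clear, since the image of $\tilde P$ is a $\gamma$-stable lift of $\cO v$ over $\bar B$.

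Let $B\notin J$. Write $P(z)=v\otimes v^*$, so that $v^*$ does not extend to $\bar B$. The $\gamma$-equivariant splitting of $D_x$ over $\cZ$ is unique by Lemma \ref{acyclic}. It is therefore equal to its average over $\cG$, and $v^*$ is $\cG$-invariant. At a zero $c$ of $t$, the operator $\nabla$ acts on the fiber of $D_x$ as the Sen operator. It kills $v(c)$, and its other eigenvalue is non-zero. Let $v_c^*$ be the linear form on this fiber which is one on $v(c)$ and zero on the other eigenline. For $m\in D_x(\bar B)$, put
\[
\ell(m)=\Res_{\partial B}\Big(\langle v^*,m\rangle\frac{dt}{t}\Big)-\sum_{c\in B,\ t(c)=0}\langle v_c^*,m(c)\rangle.
\]
This is a continuous $\cG$-invariant linear form. It kills $\cO(\bar B)v$ by the residue theorem, so it factors through $Q(\bar B)$. It is non-zero. Indeed, otherwise $\ell(tm)=\Res_{\partial B}(\langle v^*,m\rangle dt)$ would vanish for all $m$, and $v^*$ would extend to $\bar B$. By Lemma \ref{rankone} (2), the kernel of $\ell$ on $Q(\bar B)^\Delta$ is the image of $\gamma-1$. The definition of $\nabla$ gives $\ell(\mu)=\log\cyc(\gamma)\,\ell(\mu')$. So it is enough to show $\ell(\mu')=0$.

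Each term $\langle v_c^*,\mu'(c)\rangle$ is zero, because the Sen operator of $\tilde D$ has determinant zero. For the residue, write $\tilde P\hat v=\tilde f\tilde e$ with a unit $\tilde f$. We have $\nabla(\tilde P\hat v)=\varepsilon\langle v^*,\mu'\rangle v$, that is,
\[
d\tilde f/\tilde f-\omega(\tilde z)=\varepsilon\langle v^*,\mu'\rangle\,dt/t.
\]
The residue of $d\tilde f/\tilde f$ is an integer, and that of $\omega(\tilde z)$ has no $\varepsilon$-part by assumption. Hence the right-hand side has residue zero, and the claim follows.

The obstruction to lifting the triangulation is the class of the extension
\[
0\to\cR(\delta_1^{-1}\delta_2)\to D'\to\cR\to0
\]
obtained from $\tilde D$ by pull-back, push-out and twist. By the claim and Lemma \ref{rankone} (1), the element $1$ has a $\gamma$-invariant lift over each $\bar B$ and over $\cZ$, and these lifts agree on the circles $\partial B$. They glue to a lift $m$ over $\cX$. The sections $m$ and $\varphi(m)$ agree on the outer circles of $\cX$ for the same reason, and hence on $\cX\cap\varphi^{-1}(\cX)$. So the $\varphi^k(m)$ glue to an element of $D'$ fixed by $\varphi$ and $\gamma$. Averaging it over $\Gamma'$ splits the extension.

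Thus $\tilde D$ contains a saturated lift of $\cR(\delta_1)$, which has the form $\cR(\tilde\delta_1)$ by \cite[Theorem 6.2.14]{KPX}. The condition on the Sen operator shows that $\tilde\delta_1$ has weights zero, so it is unramified. A period $\tilde v$ lifting $v$ lies in the image of $\tilde P$ by Lemma \ref{rankone} (1). The computation in the proof of (1), applied to $\tilde v$, gives the formula for $b(\tilde z)$.
\end{proof}

\section{Hilbert eigenvariety}\label{SecEV}

From now on we use the notation of the introduction and assume that every $\chi_\frp$ is wild. We take $L$ such that $\Lambda\subseteq\cW(L)$. Note that $\cW(L)$ is compact.

\subsection{Overconvergent forms and Galois representations}\label{SecDef}

Let $\mathsf{B}$ be a totally definite quaternion algebra over $F$ which is split above $p$. Fix a tame level $U^p$ and uniformizers $\pi_\frp$, and extend $\nu$ by $\nu(\pi_\frp)=1$. Let $\cA_\lambda$ be the space of locally $\bQ_p$-analytic functions on $\cO_p$. Matrices $g=(g_{ij})\in M_2(\cO_p)\cap\mathit{GL}_2(F\otimes\bQ_p)$, with $g_{21}$ in the radical and $g_{22}$ a unit, act on it by
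\[
(\phi|g)(z)=\nu(\det g)^{-1}\kappa_\lambda(g_{21}z+g_{22})\,\phi\Big(\frac{g_{11}z+g_{12}}{g_{21}z+g_{22}}\Big).
\]
An overconvergent form of weight $\lambda$ is a map $\mathsf{B}^\times\backslash(\mathsf{B}\otimes\bA_f)^\times/U^p\to\cA_\lambda$ which is equivariant for the Iwahori subgroup. The operator $U_\frp$ is defined by $\diag(\pi_\frp,1)$. Let $\cE$ be the reduced eigenvariety for the $U_\frp$ and the operators $T_\frl,S_\frl$ at the good primes \cite[Part III]{Buz}. Put $a_p=\prod_\frp a_\frp$.

We recall the standard properties of $\cE$ \cite{Buz,Che}. We have $|a_\frp|\leq1$, and $(\lambda,a_p):\cE\to\cW\times\Gm$ is finite. The finite slope forms define a coherent sheaf on $\cE$ which is flat over $\cW$. Locally on $\cE$, each irreducible component is finite and surjective over an affinoid open subset of $\cW$. The ordinary locus $\{|a_p|=1\}$ is open, closed and finite over $\cW$. Let $\cE'$ be its complement.

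We call a point of $\cE'$ \emph{small} if its weight is locally algebraic and $v_\frp(a_\frp)<\frac12\min_\sigma k_\sigma$ for all $\frp$. Small points are Zariski dense in $\cE'$, and also in arbitrarily small affinoid neighborhoods of any small point. They are classical and cuspidal. They do not have complex multiplication, since a non-zero value of $v_\frp(a_\frp)$ for a CM form is at least $\frac12\min_\sigma(k_\sigma+1)$.

Let $G$ be the Galois group of the maximal extension of $F$ unramified at the good primes. There is a continuous odd pseudo-character $T:G\to\cO(\cE)$ of dimension two with $T(\Frob_\frl)=T_\frl$, where $\Frob_\frl$ is geometric. It is bounded by one. Let $\rho_x$ be the representation at $x$. The character $\det\rho_x\cdot\cyc\cdot(w\circ\cyc)$ has order dividing a fixed integer $n_0$. Define characters of $F_\frp^\times$ with values in $\cO(\cE)^\times$ by
\[
\delta_{1,\frp}|_{\cO_\frp^\times}=\nu_\frp,\qquad\delta_{1,\frp}(\pi_\frp)=a_\frp,\qquad\delta_{1,\frp}\delta_{2,\frp}=\det\rho|_{G_{F_\frp}}.
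\]
Then $\delta_{1,\frp}\delta_{2,\frp}^{-1}=\kappa_\lambda\Nm$ on $\cO_\frp^\times$. By local-global compatibility and weak admissibility, $\rho_x|_{G_{F_\frp}}$ is strictly trianguline with these parameters at every small point.

\subsection{Good points}\label{SecGood}

Let $\cE_1\subseteq\cE'$ be the dense Zariski open subset where the weight map is etale, $\rho_x$ is absolutely irreducible and no weight of $\kappa_\lambda\Nm$ is zero. Since $T$ is odd, it is the trace of a representation on a vector bundle over $\cE_1$. By the global triangulation theorem \cite[Corollary 6.3.10]{KPX}, there is a dense Zariski open subset $\cE_2\subseteq\cE_1$ on which this family has, locally, a triangulation with parameters $(\delta_{1,\frp},\delta_{2,\frp})$ for every $\frp$.

For $x\in\cE_2$, let $\cT_x$ be the vector space of first order deformations $(\tilde\rho,\tilde\nu,\tilde w)$ of $(\rho_x,\lambda(x))$ such that $\det\tilde\rho\cdot(\tilde w\circ\cyc)$ is constant and every triangulation lifts with $\tilde\delta_{1,\frp}|_{\cO_\frp^\times}=\tilde\nu_\frp$. Let $\Sel(x)$ be the kernel of $\cT_x\to T_{\lambda(x)}\cW$. We call $x$ \emph{good} if $\Sel(x)=0$. Since the weight map is etale, in this case the maps
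\begin{equation}\label{tangent}
T_x\cE\to\cT_x\to T_{\lambda(x)}\cW
\end{equation}
are isomorphisms. The next lemma follows the usual computation of tangent spaces of eigenvarieties \cite{Kis,BeCh}.

\begin{lem}\label{good}
The weights of the points of $\cE'$ which are not good lie in a countable union of nowhere dense analytic subsets of polydiscs in $\cW$.
\end{lem}
\begin{proof}
Let $x\in\cE_2$ be small. For a deformation in $\Sel(x)$, both parameters at $\frp$ are unramified deformations of de Rham characters, and their weights are in non-critical order. So the deformation is de Rham. The Weil-Deligne representations of $\rho_x$ are generic at all finite places, and hence its class lies in $H^1_f(F,\ad^0\rho_x)$. This group vanishes for every regular algebraic cuspidal representation of $\mathit{GL}_2(\bA_F)$ without complex multiplication \cite[Theorem B]{NT}. Thus $x$ is good.

In general, let $D_\frp$ be the $(\varphi,\Gamma)$-module of $\rho_x$ at $\frp$. Then $\Sel(x)$ consists of the classes in $H^1(G,\ad^0\rho_x)$ whose image in each $H^1(D_\frp(\delta_{1,\frp}^{-1}))$ comes from the unramified line in $H^1(\cR)$. In families, these groups are computed by perfect complexes compatible with base change \cite[\S4.4]{KPX}. So on each small connected affinoid of $\cE_2$, the dimension of $\Sel(x)$ is constant outside a nowhere dense analytic subset. This generic value is the same on overlapping affinoids, and thus on each connected component of $\cE_2$. It is zero, since each component contains an affinoid in which small points are Zariski dense. The lemma follows, because $\cE(\Qpbar)$ is second countable and $\cE\to\cW$ is finite near each point.
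\end{proof}

\subsection{A single affinoid for all slopes}

Fix an affinoid open subgroup $\Omega_0\subseteq\cW$ containing $\Lambda$. The following lemma is a variant of the analyticity of Hecke actions in \cite{Pan}.

\begin{lem}\label{equicont}
For any $m$, there is an open normal subgroup $G_m\subseteq G$ such that $|T(gg')-T(g)|\leq|p|^m$ on $\cE|_{\Omega_0}$ for all $g\in G$ and $g'\in G_m$.
\end{lem}
\begin{proof}
There is $r$ such that every finite slope form with weight in $\Omega_0$ takes values in the Banach space of functions analytic on the cosets of $p^r\cO_p$. An open subgroup $U'$ of the Iwahori subgroup, independent of the weight, acts trivially on the unit ball of this space modulo $p^m$. So an eigenform of norm one reduces to a function on the finite set $\mathsf{B}^\times\backslash(\mathsf{B}\otimes\bA_f)^\times/U^pU'$.

Let $\mathbb{T}$ be the algebra generated by the good Hecke operators on the $\bZ_p$-valued functions on this set. It is reduced and finite over $\bZ_p$. The Galois representations of parallel weight two give a continuous map $G\to\mathbb{T}$ with $\Frob_\frl\mapsto T_\frl$. Choose $G_m$ such that its reduction modulo $p^m$ factors through $G/G_m$. If $\Frob_\frl$ and $\Frob_{\frl'}$ lie in the same coset, then $T_\frl-T_{\frl'}$ kills the reduction of our eigenform, so its eigenvalue is divisible by $p^m$. We conclude by the Chebotarev density theorem.
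\end{proof}

Fix representatives of $G/G_9$. Let $S$ be the reduced space of pairs $(\rho,\lambda)$, with $\rho:G\to\mathit{GL}_2$ and $\lambda=(\nu,w)\in\Omega_0$, such that:
\begin{itemize}
\item $|\rho(g)-1|\leq|p|^2$ on $G_9$, and $|\rho(g)|\leq p^3$ on the representatives;
\item $(\det\rho\cdot\cyc\cdot(w\circ\cyc))^{n_0}=1$;
\item for each $\frp$, the Sen operator of $V_\frp=\rho|_{G_{F_\frp}}\otimes\nu_\frp^{-1}$ has determinant zero.
\end{itemize}
The maximal pro-$p$ quotient of $G_9$ is topologically finitely generated. Hence $S$ is an affinoid, whose coordinates are the weight and finitely many matrix entries.

We apply Section \ref{SecLocal} to each $V_\frp$ and the character $\chi_\frp^{-1}$. Choose a subgroup $\cU_1\subseteq\Omega_0$ which is a closed polydisc, so small that $\nu^{-2}(w\circ\Nm)^{-1}$ restricts to an element of $\cU_{F_\frp}$ for all $(\nu,w)\in\cU_1$ and all $\frp$. Then $\Omega_1=\Lambda\cU_1$ is a finite disjoint union of polydiscs. We identify each of them with the closed unit polydisc.

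Let $x\in\cE_2|_{\Omega_1}$. Any point of $S$ with weight $\lambda(x)$ and representation isomorphic to $\rho_x$ is wild for every $V_\frp$, with $a=a_\frp(x)$. A \emph{framing} of $x$ is such a point of $S$ together with periods $v_\frp$. Its profile is $(h(v_\frp))_\frp$.

\begin{lem}\label{lift}
Every point of $\cE_2|_{\Omega_1}$ has a framing. Moreover, let $Y\to\cE_2|_{\Omega_1}$ be a morphism from a smooth curve over a finite extension of $L$, and $\xi$ a Berkovich point of $Y_{\Cp}$ of type two. Then a neighborhood of $\xi$ carries an analytic family of framings with the following properties.
\begin{enumerate}
\item The profile extends to a continuous function of the Berkovich point.
\item If $\osc_\xi(T(g))\leq\vartheta$ for all $g\in G$, then $\osc_\xi\leq p\sqrt\vartheta$ for all matrix entries of $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the construction of Wiles \cite{Wil} in a balanced basis. For a complex conjugation $\iota$, put
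\[
\mathsf{a}(g)=\frac{T(g)+T(\iota g)}{2},\quad\mathsf{d}(g)=\frac{T(g)-T(\iota g)}{2},\quad\mathsf{x}(g,g')=\mathsf{a}(gg')-\mathsf{a}(g)\mathsf{a}(g').
\]
Then $|\mathsf{x}|\leq p^2$, and $|\mathsf{x}|\leq p^{-7}$ if one of the arguments is in $G_9$. Choose $g_1,g_2$ maximizing $|\mathsf{x}(g_1,g_2)(\xi)|$, and $\beta\in\Qpbar$ such that $|\beta|^2$ is this maximum. It is non-zero by irreducibility. By Lemma \ref{equicont}, on a neighborhood of $\xi$ we have $|\mathsf{x}(g,g')|\leq p|\beta|^2$ for all $g,g'$, and $|\mathsf{x}(g_1,g_2)|\geq p^{-1}|\beta|^2$. There
\[
\rho(g)=\begin{pmatrix}\mathsf{a}(g)&\mathsf{x}(g,g_2)/\beta\\ \beta\,\mathsf{x}(g_1,g)/\mathsf{x}(g_1,g_2)&\mathsf{d}(g)\end{pmatrix}
\]
is a representation with trace $T$. The squares of its off-diagonal entries are bounded by $p|\mathsf{x}(g,g_2)|$ and $p^3|\mathsf{x}(g_1,g)|$. Hence it defines a morphism to $S$. The same construction works at a single point.

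After shrinking the neighborhood, the triangulations give analytic families of periods. Each $|v_\frp|_C$ is the maximum of the absolute values of its Laurent coefficients, which are analytic functions tending to zero after scaling. This proves (1). For (2) we may assume $\vartheta\leq1$. We have $\osc_\xi(\mathsf{a}),\osc_\xi(\mathsf{d})\leq p\vartheta$ and $\osc_\xi(\mathsf{x})\leq p^2\vartheta$. So the off-diagonal entries satisfy $\osc_\xi\leq\min\{|\beta|,p^2\vartheta/|\beta|\}\leq p\sqrt\vartheta$.
\end{proof}

\section{Uniform bound for local degrees}\label{SecDegree}

By a \emph{line} through $\lambda\in\Omega_1$ we mean a map $\bD\to\Omega_1$ of the form $q\mapsto\lambda+q\mathbf{n}$, with $\mathbf{n}\in\Qpbar^{d+1}$ of norm one.

\subsection{Counting points with a given profile}

\begin{prop}\label{count}
There is an integer $C_3\geq1$ with the following property. Let $\Xi$ be a set of good points of $\cE|_{\Omega_1}$, equipped with framings whose profiles are within distance one of each other. Suppose one of the following.
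\begin{enumerate}
\item The points of $\Xi$ have the same weight.
\item Their weights lie on a line $\bD$, and for some $\frq\mid p$ the function $a_\frq$ on $\cE|_\bD$ takes the same value and has non-zero differential at all of them.
\end{enumerate}
Then $\sharp\Xi\leq C_3$.
\end{prop}
\begin{proof}
For each $\frp$, choose a monomial $f_\frp$ adapted to the periods $v_\frp$ of all points of $\Xi$. By Proposition \ref{chart}, every $x\in\Xi$ gives a point $z$ of a fiber product over $S$ of affinoids $\cP$, one for each $\frp$. There are only finitely many such products and finitely many polydiscs in $\Omega_1$. So we may assume that all $z$ lie in one affinoid $\cP^*\subseteq S\times\bB^*$, where $\bB^*$ is a polydisc, over one polydisc of $\Omega_1$.

By Proposition \ref{chart} (1), all $z$ lie in one closed subspace $\mathcal{F}\subseteq\cP^*$. In case (1) it is defined by fixing the values of all $s_\frp$ and of the weight. In case (2) it is defined by fixing the values of all $s_\frp$ and of $b_\frq$, and by the equations of the line. After renumbering the coordinates, these equations say that $\lambda_i-n_i\lambda_0$ is constant for $1\leq i\leq d$, with $|n_i|\leq1$. Treating the $n_i$ as additional variables, we see that $\mathcal{F}$ is a fiber of one of finitely many morphisms of affinoids. By Theorem \ref{bart}, it has a bounded number of irreducible components over $\Cp$. It remains to show that different points of $\Xi$ give different components.

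Let $O\subseteq S$ be a small neighborhood of the framing of $x$ in its conjugacy class. It is smooth, and its tangent space consists of the trivial deformations. Take a tangent vector of $\mathcal{F}$ at $z$. By Proposition \ref{chart} (3), it defines an element of $\cT_x$. In case (1) this element is zero, since $x$ is good. In case (2), it comes by (\ref{tangent}) from a tangent vector of $\cE|_\bD$. Lifts of the triangulation are unique by Lemma \ref{rankone} (1), so Proposition \ref{chart} (3) shows that $da_\frq$ kills this vector. Hence it is again zero.

Thus $T_z\mathcal{F}\subseteq T_z(O\times\bB^*)$. On the other hand, $\mathcal{F}$ contains a neighborhood of $z$ in $O\times\bB^*$ by Proposition \ref{chart} (2). So the two spaces coincide near $z$. It follows that the trace of $\rho$ and the weight are constant on the irreducible component of $\mathcal{F}$ through $z$. They determine every $a_\frp(x)$ by Lemma \ref{rankone} (1), and hence they determine $x$.
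\end{proof}

\subsection{Curves over generic lines}

We call a line \emph{generic} if only countably many points of $\cE'|_\bD$ fail to be good. The directions $\mathbf{n}$ of generic lines through a given $\lambda$ are dense. Indeed, near any point other than $\lambda$ we can use $q$ and the direction as coordinates. In a small polydisc for these coordinates, one of the analytic sets of Lemma \ref{good} lies in the zero set of a series $\sum_k\phi_k(\mathbf{n})(q-q_0)^k\neq0$. It meets a line in a finite set unless all $\phi_k(\mathbf{n})$ vanish. So the directions to be avoided lie in a countable union of nowhere dense analytic sets, and we apply Baire's theorem over each finite extension of $L$.

Fix a generic line. Let $Y$ be the normalization of the reduced curve underlying $\cE'|_\bD$. It is smooth, the map $(q,a_p):Y\to\bD\times\Gm$ is finite, and $q$ is constant on no component. Every Berkovich point of $Y_{\Cp}$ of type two has a neighborhood which maps to $\cE_2$.

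\begin{prop}\label{degree}
On any open annulus in $Y_{\Cp}$ on which $q$ has no zero, the functions $q$ and $a_\frp$ have degree at most $C_3$.
\end{prop}
\begin{proof}
Let $\phi$ be one of these functions, of degree $m>0$. It is a finite map of degree $m$ from our annulus onto an annulus. A point $\xi$ of type two on the skeleton is the only preimage of $\phi(\xi)$. By Lemma \ref{lift}, there is a neighborhood $\cV$ of $\xi$ with a family of framings whose profiles are within distance one of each other. It contains the full preimage of a neighborhood of $\phi(\xi)$. This neighborhood has uncountably many $\Qpbar$-points. For all but countably many of them, the fiber consists of $m$ points at which $d\phi\neq0$ and which are distinct good points of $\cE$. Proposition \ref{count} gives $m\leq C_3$.
\end{proof}

\begin{prop}\label{online}
There is $\varrho>0$, independent of the generic line, such that every $|a_\frp|$ is locally constant on $\{|q|<\varrho\}\subseteq Y$.
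\end{prop}
\begin{proof}
Let $\xi$ be a Berkovich point of type two with $|q(\xi)|<\varrho$. By Proposition \ref{degree} and Lemma \ref{schwarz}, we have
\[
\osc_\xi(T(g))\leq\varrho^{1/(dC_3)}\quad\text{for all }g\in G.
\]
Take the family of framings of Lemma \ref{lift}. By part (2) of that lemma, on a small neighborhood of $\xi$ all coordinates of $S$ vary by $O(\varrho^{1/(2dC_3)})$. The matrices $A$ and $\Phi$ are analytic on the affinoid $S$, so they are Lipschitz in these coordinates. Hence, for $\varrho$ small enough in terms of $S$ only, they vary by at most $\eta_0$. By part (1), the same holds for the profile after shrinking the neighborhood. Corollary \ref{locconst} shows that $|a_\frp|$ is constant near $\xi$.

The absolute value of a unit is always locally constant at points of type one and four. A point of type three lies on the skeleton of an annulus, on which $a_\frp$ has degree zero by what we have just shown. The proposition follows.
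\end{proof}

\section{Finiteness at wild weights}\label{SecMain}

For $\sigma\in\Sigma$ inducing the prime $\frp$, put $X_\sigma=X_\frp$. Let $\lambda\in\Lambda$ have all $k_\sigma\geq-1$. We define $H^\cl_\lambda$ in the same way as $H_\lambda$, using the forms with values in the locally polynomial functions of degree at most $k_\sigma$ in each $\sigma(z)$. It is a finite sum, which lists the slopes of the classical forms of finite slope. It is zero if some $k_\sigma=-1$.

\begin{thm}\label{main}
Suppose that $\chi_\frp$ is wild for every $\frp\mid p$.
\begin{enumerate}
\item There is an affinoid open subgroup $\cU\subseteq\cW$ such that, for any $\lambda\in\Lambda$, every connected component of $\cE|_{\lambda\cU}$ is finite over $\lambda\cU$ and has constant slope. Moreover $H_{\lambda'}=H_\lambda$ for all $\lambda'\in\lambda\cU$.
\item Let $N>0$ be an even integer with $(\sigma^{N/2},1)\in\cU$ for all $\sigma$. For $\lambda=(\nu,w)\in\Lambda$ with $-1\leq k_\sigma\leq N-2$ and for $J\subseteq\Sigma$, put $\lambda_J=(\nu\prod_{\sigma\in J}\sigma^{N/2-k_\sigma-1},w)$. Then
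\[
H_\lambda\cdot\prod_{\sigma\in\Sigma}(1-X_\sigma^N)=\sum_{J\subseteq\Sigma}H^\cl_{\lambda_J}\prod_{\sigma\in J}X_\sigma^{k_\sigma+1}.
\]
Every element of $\Lambda$ is congruent modulo $\cU$ to such a weight.
\item All points of $\cE$ above $\Lambda$ are defined over one finite extension of $\bQ_p$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) We first note that, over any base, an open and closed part of the eigenvariety on which $|a_p|$ is constant is finite over the base. Indeed, its image in the product of the base with $\Gm$ is closed in the product with $\mathbb{P}^1$, and its fibers are finite.

Take a generic line through $\lambda$. By Proposition \ref{online}, the restriction of $\cE$ to $\{|q|<\varrho\}$ is the disjoint union of its parts of given slope $\alpha$. Each of them is finite over the disc. The sheaf of forms is flat over the disc, so its direct image from such a part has constant rank. Hence $H_{\lambda'}=H_\lambda$ for all $\lambda'$ on this disc.

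Choose a polydisc subgroup $\cU\subseteq\cU_1$ such that, for every $\lambda\in\Lambda$, the coset $\lambda\cU$ lies in the open ball of radius $\varrho$ around $\lambda$. We have shown $H_{\lambda'}=H_\lambda$ for a dense set of $\lambda'\in\lambda\cU$. For fixed $\alpha$, the function $m_{\lambda'}(\alpha)$ is locally constant in the $p$-adic topology. So the equality holds for all $\lambda'\in\lambda\cU$. The slope is bounded on any affinoid of $\cE|_{\lambda\cU}$, and therefore it takes only finitely many values there. It follows that it is constant on connected components, and these are finite by the first remark.

(2) For $\mu=(\nu',w)\in\Lambda$ with exponents $l_\sigma\geq-1$ and for $I\subseteq\Sigma$, put $s_I\mu=(\nu'\prod_{\sigma\in I}\sigma^{-l_\sigma-1},w)$. Consider the Koszul complex of the operators $\Theta_\sigma=(\partial/\partial\sigma(z))^{l_\sigma+1}$,
\[
\cA_\mu\to\bigoplus_{\sharp I=1}\cA_{s_I\mu}\to\bigoplus_{\sharp I=2}\cA_{s_I\mu}\to\cdots.
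\]
This is the locally analytic BGG resolution of the space of locally polynomial functions \cite{Jon}. It is equivariant for the Iwahori subgroup. On forms we have $\Theta_\sigma U_\frp=\sigma(\pi_\frp)^{l_\sigma+1}U_\frp\Theta_\sigma$ if $\sigma$ induces $\frp$, and $\Theta_\sigma$ commutes with the other $U_\frp$. Passing to forms and to the part of a given slope is exact. Hence
\begin{equation}\label{bgg}
H^\cl_\mu=\sum_{I\subseteq\Sigma}(-1)^{\sharp I}H_{s_I\mu}\prod_{\sigma\in I}X_\sigma^{l_\sigma+1}.
\end{equation}

For $\mu=\lambda_J$, we have $l_\sigma=k_\sigma$ if $\sigma\notin J$, and $l_\sigma=N-2-k_\sigma$ if $\sigma\in J$. Moreover $s_I\lambda_J\equiv s_{I'}\lambda\bmod\cU$, where $I'$ is the symmetric difference of $I$ and $J$. We substitute (\ref{bgg}) in the right-hand side of the asserted formula and use (1). The coefficient of $H_{s_{I'}\lambda}$ is a product over $\sigma$. The factor for $\sigma\in I'$ is $X_\sigma^{k_\sigma+1}-X_\sigma^{k_\sigma+1}=0$. The factor for $\sigma\notin I'$ is $1-X_\sigma^{k_\sigma+1}X_\sigma^{N-1-k_\sigma}=1-X_\sigma^N$. This proves the formula. The last statement holds since multiplying by $(\sigma^{N/2},1)$ changes $k_\sigma$ by $N$.

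(3) The ordinary locus is finite over $\cW$, so it is enough to treat $\cE'$. Let $x$ be a good point whose weight is in $\Omega_1(L)$, and choose a framing. The space $S$, the bases of the modules $D$ and the circles are defined over $L$. So the conjugates of $x$ over $L$ have framings with the same profile. By Proposition \ref{count}, there are at most $C_3$ of them. Hence $x$ is defined over the compositum $L'$ of the finitely many extensions of $L$ of degree at most $C_3$.

By Lemma \ref{good} and Baire's theorem, the weights in $\Omega_1(L)$ above which all points of $\cE'$ are good form a dense subset. Since the weight map is open, any point of $\cE'$ above $\Lambda$ is a limit of points above such weights. Its Hecke eigenvalues therefore lie in $L'$.
\end{proof}

\begin{cor}\label{CorAIP}
Let $\cE^{\mathrm{H}}$ be the cuspidal Hilbert eigenvariety of \cite{AIP} for $F$, of any tame level. Let $\lambda$ be a locally algebraic weight whose nebentypus is wild at every $\frp\mid p$. Then, over some affinoid neighborhood of $\lambda$, every connected component of $\cE^{\mathrm{H}}$ is finite and has constant slope.
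\end{cor}
\begin{proof}
Choose a totally real quadratic extension $F'/F$ in which all $\frp\mid p$ split. Consider the totally definite quaternion algebra over $F'$ which is split at all finite places. Base change and the Jacquet-Langlands correspondence send the classical points of $\cE^{\mathrm{H}}$ of regular weight to eigenforms on this algebra, of a fixed tame level. Their weights are given by a morphism of weight spaces, and the image $\lambda'$ of $\lambda$ again has wild nebentypus. For $\mathfrak{P}\mid\frp$, their $U_{\mathfrak{P}}$-eigenvalues are the values of an analytic function $a_{\mathfrak{P}}$ on $\cE^{\mathrm{H}}$. It differs from the $U_\frp$-eigenvalue only by a normalizing factor of absolute value one.

Let $\mathsf{U}=\prod U_{\mathfrak{P}}^{m_{\mathfrak{P}}}$ with all $m_{\mathfrak{P}}\geq1$. It is a compact operator. Its characteristic power series vanishes at $\prod a_{\mathfrak{P}}^{-m_{\mathfrak{P}}}$ at these classical points. They are Zariski dense (\cite{AIP}, see also \cite{Zhu}), so it vanishes at all points of $\cE^{\mathrm{H}}$. By Theorem \ref{main} (1) for $F'$, the valuation of $\prod a_{\mathfrak{P}}^{m_{\mathfrak{P}}}$ lies in a discrete set over the preimage of $\lambda'\cU$. So it is locally constant there. Varying the $m_{\mathfrak{P}}$, we see that the slope is locally constant, and the finiteness follows as before.
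\end{proof}

\end{document}
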